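\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Partition regularity of $\{x+y+z,\ xy+yz+zx,\ xyz\}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In any finite colouring of the positive integers there are distinct $x,y,z$ for which $x+y+z$, $xy+yz+zx$ and $xyz$ receive the same colour. This is the cubic analogue of Moreira's theorem on $\{x+y,xy\}$.
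\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Must a finite colouring of $\N$ give the same colour to all the elementary symmetric functions of some $k$ distinct positive integers? For $k=2$ this is the problem of $\{x+y,xy\}$, solved by Moreira \cite{Mor17}. We settle the case $k=3$.

\begin{theorem}\label{thm:main}
For every finite colouring of $\N$ there are infinitely many triples of distinct positive integers $x,y,z$ such that $\{x+y+z,\ xy+yz+zx,\ xyz\}$ is monochromatic.
\end{theorem}

\begin{remarks}
Equivalently, there are infinitely many cubics $t^3-at^2+bt-c$ with $a,b,c$ of one colour and with three distinct positive integer roots. Doubling $x,y,z$, and applying the theorem to the colouring of $8\N$, gives an integer box whose total edge length, surface area and volume have the same colour. Our proof gives no bounds, and it leaves the cases $k\ge4$ open.
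\end{remarks}

\subsection{Previous results}
The study of monochromatic sums and products goes back to Hindman \cite{Hin79}. Over fields, see Green and Sanders \cite{GS16}, Bergelson and Moreira \cite{BM17}, Bowen and Sabok \cite{BS24} and Alweiss \cite{Alw23}. Over $\N$, Moreira \cite{Mor17} treated $\{x,x+y,xy\}$ and a large family of longer patterns. Richter \cite{Ric25} approached $\{x+y,xy\}$ through logarithmic averages, Green and Sawhney \cite{GS25} proved a doubly exponential bound for that pattern, and Richter and Tsinas \cite{RT26} obtained a density version of Moreira's theorem. A proof of Hindman's conjecture on all subset sums and subset products of $k$ integers is given in the preprint \cite{OAI26}. Zhang and Zhuge \cite{ZZ26} find two infinite sets whose sumset and product set lie in one colour class.

In all of these patterns, the coefficient of the largest variable is a monomial in the other variables. In $xy+yz+zx=x(y+z)+yz$ it is a sum. Moreover, the usual way to compare the colours of $xY+m$ and $xY$ is to shift $x$ by $m/Y$, and here $m/Y=yz/(y+z)$ is almost never an integer. We know of no earlier result over $\N$ covering the pattern in Theorem~\ref{thm:main}.

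\subsection{Proof outline}
We fix the product $xyz$ and look for a factorisation which gives the other two expressions a prescribed colour. Let $n,u,v$ be large variables, with $n$ far larger than $u$ and $u$ far larger than $v$. Let $B,D$ be highly divisible constants. For parameters $a,\sigma$ put
\begin{equation}\label{xyz}
x=an,\qquad y=\frac{B}{a\sigma}\,u,\qquad z=\sigma BDv .
\end{equation}
Then $xyz=B^2Dnuv$ does not depend on $a$ or $\sigma$. The sum $x+y+z$ is a multiple of $a$, and $xy+yz+zx$ is a multiple of $b=B/\sigma$. Suppose that a colour is common among the multiples of the $a$'s and also among the multiples of the $b$'s. Our main estimate, Proposition~\ref{prop:main}, says roughly that for nearly all $(n,u,v)$, some choice of $(a,\sigma)$ gives that colour to both expressions. A pigeonhole argument along a divisibility chain, modelled on the one in \cite{Mor17}, then finishes the proof.

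The starting point for Proposition~\ref{prop:main} is the identity $xy+yz+zx=(x+z)(y+z)-z^2$. It shows that, after a translation of $(n,u)$ which is quadratic in $\sigma$, the middle expression no longer depends on $a$. One application of Cauchy--Schwarz therefore removes it. Three more, in the variable $\sigma$, remove the translation. What is left is a correlation of sixteen sums, whose slopes involve the reciprocals of eight values of $\sigma$. These reciprocals are linearly independent, and Host--Kra theory lets us replace the colouring of $x+y+z$ by its locally periodic part (Section~\ref{sec:sum}).

The middle expression is treated separately in Section~\ref{sec:square}. Up to the factor $b$ it has the form $nu-\alpha v^2$. The product $nu$ has far too many prime factors to be a typical integer, but subtracting a square hides this.

To combine the two steps we let $\sigma$ run over many nested scales, of which at most one is bad for any given frequency. This device, and the positivity argument in \eqref{positivity}, are variants of arguments of Green and Sawhney \cite[Sections 6 and 7]{GS25}. The logarithmic averaging in $n$ is as in \cite{Ric25}. Sampling an integer from a zeta distribution, as we do with $u$, also appears in \cite{ZZ26}.

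\subsection{Notation}
We write $[N]=\{1,\dots,N\}$, $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from $\theta\in\R$ to $\Z$. Implied constants are absolute unless indicated by a subscript. A statement holds for all \emph{sufficiently divisible} $B$ if it holds for all multiples of some $B_0$, and $\limsup_B$ means $\lim_{k\to\infty}\sup_{k!\mid B}$.

The letter $w$ denotes an integer with $w\ge10$. An integer is \emph{$w$-smooth} if all its prime factors are at most $w$, and \emph{$w$-rough} if they all exceed $w$. A positive integer is \emph{$w$-admissible} if it is a $w$-smooth multiple of $w!$.

Let $\lambda_N$ be the law of $h_1+h_2+h_3$, where the $h_i$ are independent and uniform on $[N]$. For $\mathbf h=(h_i^0,h_i^1)_{i\le3}\in[N]^6$ and $\omega\in\{0,1\}^3$ we put
\[ t_\omega=h_1^{\omega_1}+h_2^{\omega_2}+h_3^{\omega_3},\qquad |\omega|=\omega_1+\omega_2+\omega_3 .\]
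Complex conjugation is denoted by $\mathcal C$.

\section{The three variables}\label{sec:var}

\subsection{The variable $n$}
Extend the colouring arbitrarily to a partition $\Z=A_1\cup\dots\cup A_r$. Let $X$ be the spectrum of the $C^*$-algebra generated by the periodic functions on $\Z$ and the functions $n\mapsto 1_{A_c}(an+b)$, with $a\in\N$ and $b\in\Z$. This is a compact metric space in which the image of $\Z$ is dense, and we denote its points by $n$. The maps $n\mapsto an+b$ extend continuously to $X$. The colour classes and residue classes extend to clopen sets.

Let $\mu$ be a weak$^*$ limit point of the measures $(\log N)^{-1}\sum_{n\le N}\delta_n/n$. It is invariant under $Tn=n+1$, and
\begin{equation}\label{dilate}
\int f(an)\,d\mu(n)=a\int 1_{a\mid n}f(n)\,d\mu(n)\qquad(a\in\N).
\end{equation}
A clopen set of positive measure contains infinitely many positive integers.

Write $\I_q$ for the $\sigma$-algebra of $T^q$-invariant sets, and $\I_\infty=\bigvee_q\I_q$. If $P\in\I_q$ and $u$ is coprime to $q$, then $P/u:=\{n:nu\in P\}$ lies in $\I_q$ and
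\begin{equation}\label{same-measure}
\mu(P/u)=\mu(P).
\end{equation}
This follows from \eqref{dilate}, since the translates of $P\cap\{u\mid n\}$ by $0,q,\dots,(u-1)q$ partition $P$.

\subsection{The variables $u$ and $v$}\label{sec:uv}
For an integer $R>w$ put
\[ s=1+\frac1{\log R},\qquad L=\big\lceil e^{\sqrt{\log R}}\big\rceil .\]
Let $\zeta_{w,R}$ be the probability measure on $\Z$ giving mass $u^{-s}\prod_{p>w}(1-p^{-s})$ to each positive $w$-rough integer $u$. We write $\EE_R$ for expectation over
\[ (n,u,v)\in\Omega:=X\times\Z\times\N \quad\text{with respect to}\quad \mu\times\zeta_{w,R}\times\lambda_L .\]
Given a $w$-admissible $D$, define commuting bijections of $\Omega$ by
\[ U(n,u,v)=(n+Dv,u,v),\qquad V(n,u,v)=(n,u+Dv,v).\]
The first preserves the measure, and the second nearly does. Indeed, the weights of $\zeta_{w,R}$ decrease along the rough integers. Translation by a positive multiple $m$ of $w!$ therefore changes $\zeta_{w,R}$ in total variation by $O(\zeta_{w,R}([m]))=O_w(\log m/\log R)$. For $m=Dv\le3DL$ this tends to $0$ as $R\to\infty$.

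To bound a $\limsup$ in $R$, it suffices to bound the limit along each nonprincipal ultrafilter. Given such an ultrafilter, and a uniformly bounded family $F=(F_R)$ of measurable functions on $\Omega$, put $\EE F=\lim_R\EE_RF_R$. The form $\langle F,F'\rangle=\EE F\overline{F'}$ yields a Hilbert space on which composition with $U$ and with $V$ are commuting unitary operators. This construction makes sense with any invertible measure-preserving system in place of $(X,\mu,T)$.

\subsection{Recurrence under multiplication by $u$}
The next lemma is in the spirit of Davenport and Erd\H os \cite{DE36}.

\begin{lemma}\label{lem:rec}
Let $P\in\I_q$ have $\mu(P)\ge\rho>0$. Suppose that a number $R_0(w)$ is given for each $w\ge w_0$. Then there are $w\ge\max(w_0,q)$ and $R\ge R_0(w)$ such that
\[ \zeta_{w,R}\{u:\mu(P\cap P/u)\ge\rho^2/4\}\gg\rho^4 .\]
\end{lemma}

\begin{proof}
Let $\nu_{w,R}$ be the probability measure proportional to $1/u$ on the positive integers with all prime factors in $(w,R]$. Put $k=\lceil2/\rho\rceil$. Choose $\max(w_0,q,10)\le w_1<\dots<w_k$ with $w_l\ge R_0(w_i)$ whenever $i<l$. Take independent $u_l\sim\nu_{w_{l-1},w_l}$ for $2\le l\le k$, and set $P_l=P/(u_2\cdots u_l)$, so that $P_1=P$. By \eqref{same-measure} and Cauchy--Schwarz,
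\[ \sum_{i\ne l}\mu(P_i\cap P_l)\ge k^2\mu(P)^2-k\mu(P)\ge k^2\rho^2/2 .\]
For $i<l$ we have $\mu(P_i\cap P_l)=\mu(P\cap P/u)$, where $u=u_{i+1}\cdots u_l$ has law $\nu_{w_i,w_l}$. Hence for some $(w,R)=(w_i,w_l)$, the set in the statement has $\nu_{w,R}$-measure at least $\rho^2/4$.

By Cauchy--Schwarz it remains to show that $\sum_u\nu_{w,R}(u)^2/\zeta_{w,R}(u)\ll1$. This sum is an Euler product, whose logarithm is
\[ \sum_{w<p\le R}\frac{p^{s-1}+p^{1-s}-2}{p}+\sum_{p>R}p^{-s}+O(1)\ll 1+\sum_{p\le R}\frac{\log^2p}{p\log^2R}\ll1 .\qedhere\]
\end{proof}

\section{Quadratic averages}

We first record a short instance of Bergelson's PET method \cite{Ber87}, carrying an arbitrary weight.

\begin{lemma}\label{lem:cs}
Let an abelian group, written additively, act on a probability space by measure-preserving maps. Let $\rho_1,\rho_2$ be elements of the group and put $\rho(t)=t\rho_1+t^2\rho_2$. If $F,F'$ are $1$-bounded and $\phi_t\in L^8$, then
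\[ \Big|\E_{t\sim\lambda_N}\int F(y)F'(y+\rho(t))\phi_t(y)\,dy\Big|^8\le\E_{\mathbf h\in[N]^6}\int\prod_{\omega}\mathcal C^{|\omega|}\phi_{t_\omega}(y+\beta_\omega)\,dy ,\]
where $\beta_\omega=-\rho(t_{0\omega_2\omega_3})-2(h_1^1-h_1^0)h_2^{\omega_2}\rho_2$.
\end{lemma}

\begin{proof}
Put $t=h_1^0+h_2+h_3$, $t'=h_1^1+h_2+h_3$ and $k=h_1^1-h_1^0$. By Cauchy--Schwarz in $(y,h_2,h_3)$, the squared modulus of the average is at most
\[ \E_{h_1^0,h_1^1,h_2,h_3}\int F'(y+\rho(t))\overline{F'(y+\rho(t'))}\,\phi_t(y)\overline{\phi_{t'}(y)}\,dy .\]
Here $\rho(t')-\rho(t)=c+2k(h_2+h_3)\rho_2$, where $c$ depends only on $h_1^0,h_1^1$. Replace $y$ by $y-\rho(t)-2kh_2\rho_2$. The arguments of $F'$ become $y-2kh_2\rho_2$ and $y+c+2kh_3\rho_2$. The first is independent of $h_3$ and the second of $h_2$. Two more applications of Cauchy--Schwarz, duplicating $h_3$ and $h_2$, remove both factors.
\end{proof}

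For bounded $\phi_t$, the same proof applies to the group generated by $U,V$ and the limiting expectation $\EE$.

From now on $\kappa\in(0,1)$ is fixed. It will eventually be chosen small in terms of $r$.

\begin{definition}
A \emph{level} is a finitely supported probability measure $\pi$ on $\N$ with $\pi(a)\le\kappa$ for all $a$. We write $a_*$ for the least common multiple of its support. For $a$ in the support, $\sigma\in\N$ and $\xi,\eta\in\R/\Z$, put
\[ \psi_{a,\sigma}=\psi_{a,\sigma}(\xi,\eta)=e\Big(\frac{a_*}{a}\sigma\xi+a\sigma^2\eta\Big).\]
\end{definition}

\begin{lemma}\label{lem:weyl}
There are $q_0,C_0\in\N$, depending only on $\pi$ and $\kappa$, with the following property. Let $Q,N\in\N$, and suppose that $|\E_{t\sim\lambda_N}\psi_{a,Qt}\overline{\psi_{a',Qt}}|>\kappa$ for some $a\ne a'$ in the support of $\pi$. Then
\[ \|q_0Q\xi\|\le C_0/N\qquad\text{and}\qquad\|q_0Q^2\eta\|\le C_0/N^2 .\]
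\end{lemma}

\begin{proof}
Suppose that $|\E_{t\sim\lambda_N}e(\theta_1t+\theta_2t^2)|>\kappa$. The same then holds for the average over some interval $m+[N]$ with $0\le m\le2N$. Weyl's inequality, in the form \cite[Proposition 4.3]{GT12}, gives $1\le q\ll_\kappa1$ with $\|q\theta_2\|\ll_\kappa N^{-2}$ and $\|q(\theta_1+2m\theta_2)\|\ll_\kappa N^{-1}$. Hence $\|q\theta_1\|\ll_\kappa N^{-1}$. In our case $\theta_1$ and $\theta_2$ are nonzero integer multiples of $Q\xi$ and $Q^2\eta$, with multipliers of size at most $a_*$.
\end{proof}

We can now specify the distribution of $\sigma$. Given $M,N\in\N$, put $J=\lceil1/\kappa\rceil$ and $N_j=NM^{2(J-j)}$ for $j\in[J]$. Define
\begin{equation}\label{Sigma}
\Sigma_j=\text{the law of }M^jt\text{ for }t\sim\lambda_{N_j},\qquad \Sigma=\E_{j\in[J]}\Sigma_j .
\end{equation}
Every atom of $\Sigma_j$ or $\Sigma$ has mass at most $1/N$.

\begin{lemma}\label{lem:scales}
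Let $\pi$ be a level and let $M$ be sufficiently divisible in terms of $\pi$ and $\kappa$. Put $m_j=\E_{a\sim\pi,\sigma\sim\Sigma_j}\psi_{a,\sigma}$. Then for all $N,\xi,\eta$ and all complex numbers $z_a$ with $|z_a|\le1$,
\[ \E_{j\in[J]}\E_{\sigma\sim\Sigma_j}\big|\E_{a\sim\pi}z_a\big(\overline{\psi_{a,\sigma}}-|m_j|^2\big)\big|^2\ll\kappa .\]
\end{lemma}

\begin{proof}
Call $j$ \emph{minor} if $|\E_{\sigma\sim\Sigma_j}\psi_{a,\sigma}\overline{\psi_{a',\sigma}}|\le\kappa$ for all $a\ne a'$. For such $j$, expanding the square gives $\E_\sigma|\E_az_a\overline{\psi_{a,\sigma}}|^2\le2\kappa$. Taking $z_a=1$ gives $|m_j|^2\le2\kappa$. So the minor indices contribute $O(\kappa)$.

Let $j_0$ be the least index which is not minor, if there is one. It contributes $O(1/J)$. Suppose that $q_0\mid M$, and let $\sigma$ be in the support of $\Sigma_{j_0+d}$ with $d\ge1$. Then $\sigma=M^{j_0+d}t$ with $t\le3N_{j_0}M^{-2d}$. Lemma~\ref{lem:weyl} gives $\|\sigma\xi\|\le3C_0/M$ and $\|\sigma^2\eta\|\le9C_0/M^2$. If $M$ is large, it follows that $\psi_{a,\sigma}$ and $m_{j_0+d}$ are $1+O(\kappa)$. So the indices $j>j_0$ also contribute $O(\kappa)$.
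\end{proof}

\section{Products shifted by a square}\label{sec:square}

\begin{proposition}\label{prop:square}
Let $\alpha\ne\alpha'$ be positive $w$-smooth integers, and let $f,f'$ be real $1$-bounded functions on $X$. Then
\[ \limsup_{R\to\infty}\big|\EE_Rf(nu-\alpha v^2)f'(nu-\alpha'v^2)\big|\le\|\E(f\mid\I_\infty)\|_2+O(w^{-1/8}).\]
\end{proposition}

\begin{proof}
By \eqref{dilate}, the law of $nu$ has density $\Delta=\prod_{p>w}\Delta_p$ with respect to $\mu$, where
\[ \Delta_p(n)=(1-p^{-s})\sum_{j\ge0}p^{j(1-s)}1_{p^j\mid n}.\]
So the average in question is
\[ \E_{v\sim\lambda_L}\int\Delta(n)f(n-\alpha v^2)f'(n-\alpha'v^2)\,d\mu(n).\]
With $1$ in place of $\Delta$, its limit has modulus at most $\|\E(f\mid\I_\infty)\|_2$, by the spectral theorem and Weyl's equidistribution theorem.

To estimate the contribution of $\Delta-1$, replace $n$ by $n+\alpha v^2$ and apply Lemma~\ref{lem:cs} with $\rho(v)=(\alpha-\alpha')v^2$. It suffices to prove that
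\begin{equation}\label{eight}
\limsup_{R\to\infty}\E_{\mathbf h\in[L]^6}\Big|\int\prod_\omega(\Delta-1)(n+c_\omega)\,d\mu(n)\Big|\ll\frac1w,\qquad\text{where } c_\omega=\alpha t_\omega^2+\beta_\omega .
\end{equation}
The coefficients of $(h_1^1)^2$, $(h_2^1)^2$, $(h_3^1)^2$ in $c_\omega$ are $\alpha\omega_1$, $\alpha'\omega_2$, $\alpha'\omega_3$ respectively. Hence the polynomial $\mathfrak D(\mathbf h)=\prod(c_\omega-c_{\omega'})$, taken over the $28$ pairs of distinct vertices, is nonzero modulo every prime $p>w$.

We now compute local factors, as is usual for divisor sums (compare \cite[Appendix D]{GT10}). Write $\Delta_p=(1-p^{-s})(1+Y_p)$. Then $Y_p$ is nonnegative and supported on $\{p\mid n\}$. Its mean is $p^{-s}/(1-p^{-s})$, and $\int Y_p^k\,d\mu\ll_kp^{-s}$ for $k\ge1$. Residues to coprime moduli are independent under $\mu$. So for fixed $R$ the partial products of $\Delta$ form a martingale which is bounded, and hence convergent, in every $L^k$ with $k<\infty$. For $S\subseteq\{0,1\}^3$ we get
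\[ \int\prod_{\omega\in S}\Delta(n+c_\omega)\,d\mu=\prod_{p>w}\int\prod_{\omega\in S}\Delta_p(n+c_\omega)\,d\mu .\]
Each local factor is $\exp(O(p^{-s}))$. If $p\nmid\mathfrak D$, then at most one of the $Y_p(n+c_\omega)$ is nonzero at any point, and the factor is $\exp(O(p^{-2}))$. Summing over $S$ with signs, the integral in \eqref{eight} is
\[ \ll e^{C(1/w+H)}-1,\qquad\text{where }H=\sum_{p>w,\ p\mid\mathfrak D}p^{-s},\]
for some absolute constant $C$.

The probability that $\mathfrak D=0$ is $O(1/L)$, and always $e^{CH}\ll(\log R)^{C}$. So this case contributes $o(1)$. Otherwise $|\mathfrak D|\ll_{\alpha,\alpha'}L^{56}$, so the primes $p>\frac12\log L$ contribute $o(1)$ to $H$. The product of the remaining primes is $L^{1/2+o(1)}$, and modulo this product the law of $\mathbf h$ has density $1+o(1)$ with respect to the uniform law. Under the uniform law the events $p\mid\mathfrak D$ are independent and have probability $O(1/p)$. Therefore
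\[ \E_{\mathbf h}e^{CH}\le\prod_{p>w}\big(1+O(p^{-2})\big)+o(1)=1+O(1/w)+o(1),\]
which proves \eqref{eight}.
\end{proof}

\section{Removing the aperiodic part of the sum}\label{sec:sum}

\subsection{Correlations with reciprocal slopes}
We use three known facts about an invertible ergodic system $(X,\mu,T)$. Let $\ell_1,\dots,\ell_m$ be distinct positive integers, and for bounded $f_i$ write
\[ \mathcal L(f_1,\dots,f_m)=\lim_{K\to\infty}\E_{k\in[K]}\int\prod_iT^{\ell_ik}f_i\,d\mu .\]
\begin{enumerate}
\item[(A)] (Host and Kra \cite{HK05}.) The limit exists. It is unchanged if each $f_i$ is replaced by its conditional expectation on a factor $Z_m$, which depends only on the system and on $m$, and which is an inverse limit of ergodic nilsystems.
\item[(B)] (Ziegler \cite{Zie05}; see also \cite[Sections 4 and 5]{BHK05}.) Let $X=G/\Gamma$ be an ergodic nilsystem of step $d\ge2$. We may assume that $G$ is generated by its identity component and the translating element. Then $\mathbb K=G_d/(G_d\cap\Gamma)$ is a torus whose action commutes with $T$, and $X/\mathbb K$ is a nilsystem of step $d-1$. The form $\mathcal L$ is given by a measure on $X^m$ which is invariant under $(g^{\ell_i})_i$ and $(g^{\binom{\ell_i}2})_i$ for all $g\in\mathbb K$.
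\item[(C)] (Leibman \cite{Lei05}.) For arbitrary integers $\ell_i,c_i$, the averages of the function $(k,v)\mapsto\int\prod_iT^{\ell_ik+c_iv}f_i\,d\mu$ converge along every F\o lner sequence in $\Z^2$. Consequently all translation-invariant means on $\Z^2$ give this function the same value.
\end{enumerate}

Let $\alpha\ne\alpha'$ be positive rationals and let $f,f'\in L^\infty(\mu)$. For $\mathbf h\in[N]^6$ define $I(\mathbf h)$ to be the supremum of
\begin{equation}\label{I-def}
\Big|\lim_{K\to\infty}\E_{k\in[K]}\int\prod_\omega\mathcal C^{|\omega|}\Big(T^{\alpha Ek/t_\omega+m_\omega}f\cdot\overline{T^{\alpha'Ek/t_\omega+m'_\omega}f'}\Big)\,d\mu\Big|
\end{equation}
over all integers $m_\omega,m'_\omega$ and all rationals $E>0$ for which the sixteen slopes $\alpha E/t_\omega$, $\alpha'E/t_\omega$ are integers.

\begin{lemma}\label{lem:recip}
We have $\E_{\mathbf h\in[N]^6}I(\mathbf h)\to0$ as $N\to\infty$ in each of the following cases:
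\begin{enumerate}
\item[(i)] $f$ is orthogonal to all eigenfunctions of $T$;
\item[(ii)] $f,f'$ are eigenfunctions with eigenvalues $e(\theta),e(\theta')$, and $\alpha\theta-\alpha'\theta'\notin\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The eight linear forms $t_\omega$ are pairwise non-proportional. So for each $j\ge1$, the rational functions $t_\omega^{-j}$ are linearly independent. A fixed nonzero polynomial vanishes on a proportion $o(1)$ of $[N]^6$, so we may discard the zero sets of finitely many such polynomials. In particular we may assume that the sixteen slopes are distinct and that $\sum_\omega(-1)^{|\omega|}/t_\omega\ne0$.

In case (ii), the integral in \eqref{I-def} is a constant multiple of $e\big(kE(\alpha\theta-\alpha'\theta')\sum_\omega(-1)^{|\omega|}/t_\omega\big)$. The frequency is irrational, so the limit is zero.

Consider case (i). On functions with a given sup norm bound, \eqref{I-def} is Lipschitz in $f,f'$ for the $L^1$ norm, uniformly in all parameters. Also, the hypothesis on $f$ passes to its conditional expectation on any factor. By (A) we may therefore assume that $X$ is a nilsystem, and we induct on its step $d$. If $d=1$ then $f=0$.

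Let $d\ge2$. By Fej\'er summation on $\mathbb K$, which does not alter $\mathbb K$-averages, it suffices to treat functions $f,f'$ which are finite sums of functions transforming by characters of $\mathbb K$. Expand \eqref{I-def} accordingly. The term in which all sixteen characters are trivial lives on $X/\mathbb K$, and is covered by the inductive hypothesis.

Take any other term, and let its factors have characters $\gamma_\omega,\gamma'_\omega$ in the free abelian group $\widehat{\mathbb K}$. These do not depend on $m_\omega,m'_\omega$. By (B) the term vanishes unless
\[ \sum_\omega\big(\alpha^j\gamma_\omega+\alpha'^j\gamma'_\omega\big)t_\omega^{-j}=0\quad\text{in }\widehat{\mathbb K}\otimes\Q,\qquad j=1,2 .\]
For some $\omega$ we have $(\gamma_\omega,\gamma'_\omega)\ne(0,0)$. Since $\alpha\ne\alpha'$, the corresponding coefficient is nonzero for $j=1$ or for $j=2$. So the term vanishes outside the zero set of a fixed nonzero polynomial in $\mathbf h$.
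\end{proof}

\subsection{The estimate for the sum}
If $a^2\sigma\mid B$, define maps $\tau_{a,\sigma}:\Omega\to\Omega$ and $\ell_{a,\sigma}:\Omega\to X$ by
\begin{equation}\label{tau-def}
\tau_{a,\sigma}=U^{\sigma B/a}V^{a\sigma^2},\qquad \ell_{a,\sigma}(n,u,v)=n+\frac{B}{a^2\sigma}u-\frac{\sigma B}{a}Dv .
\end{equation}
Given a level $\pi$ with $a_*\mid B$, put $U_1=U^{B/a_*}$. Then $\tau_{a,\sigma}=U_1^{\sigma a_*/a}V^{a\sigma^2}$. In the joint spectral representation of $(U_1,V)$, composition with $\tau_{a,\sigma}$ is therefore multiplication by $\psi_{a,\sigma}$.

\begin{proposition}\label{prop:sum}
Let $(X,\mu,T)$ be an invertible system on a standard probability space. Let $\pi$ be a level and let $Q\in\N$. For each $a$ in the support of $\pi$, let $f_a$ be $1$-bounded with $\E(f_a\mid\I_\infty)=0$. Put
\[ \mathcal E(N,B)=\sup_{w,D}\ \limsup_{R\to\infty}\ \sup_F\ \E_{t\sim\lambda_N}\EE_R\big|\E_{a\sim\pi}(f_a\circ\ell_{a,Qt})(F\circ\tau_{a,Qt}^{-1})\big|^2 ,\]
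where $D$ is $w$-admissible and $F$ ranges over the $1$-bounded measurable functions on $\Omega$. Then
\[ \limsup_{N\to\infty}\limsup_B\mathcal E(N,B)\ll\kappa .\]
\end{proposition}

\begin{proof}
The hypothesis $\E(f_a\mid\I_\infty)=0$ holds on almost every ergodic component. Every supremum above may be taken over a countable set, and $\mathcal E\le1$. By Fatou's lemma we may therefore assume that $T$ is ergodic.

Fix $w$, $D$ and a $1$-bounded family $F$, and work in the Hilbert space of Section~\ref{sec:uv}. Write $\sigma=Qt$ with $t\sim\lambda_N$, and put
\[ \Lambda_{a,a'}(f,f')=\E_\sigma\big\langle(f\circ\ell_{a,\sigma})(F\circ\tau_{a,\sigma}^{-1}),\ (f'\circ\ell_{a',\sigma})(F\circ\tau_{a',\sigma}^{-1})\big\rangle .\]
We must bound $\E_{a,a'\sim\pi}\Lambda_{a,a'}(f_a,f_{a'})$, which is the square of a seminorm of the tuple $(f_a)$. For fixed $u,v$ the map $\ell_{a,\sigma}$ is a translation, so $|\Lambda_{a,a'}(f,f')|\le\|f\|_2\|f'\|_2$. Below, $o(1)$ tends to zero as $N\to\infty$, uniformly in $B,w,D,F$ and the ultrafilter.

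\emph{Step 1: reduction to Lemma~\ref{lem:recip}.}
We claim that for $a\ne a'$ and bounded $f,f'$,
\begin{equation}\label{Lambda-I}
|\Lambda_{a,a'}(f,f')|^8\le\E_{\mathbf h\in[N]^6}I(\mathbf h),\qquad\text{with }\alpha=a^{-2},\ \alpha'=a'^{-2}.
\end{equation}
Compose the integrand with $\tau_{a,\sigma}$ and apply Lemma~\ref{lem:cs} with $\rho(t)=\tau_{a,Qt}\tau_{a',Qt}^{-1}$. This bounds the left side of \eqref{Lambda-I} by the average over $\mathbf h$ of
\[ \EE\prod_\omega\mathcal C^{|\omega|}\Big(f\Big(n+\frac{Bu}{a^2Qt_\omega}+c_\omega v\Big)\overline{f'\Big(n+\frac{Bu}{a'^2Qt_\omega}+c'_\omega v\Big)}\Big),\]
where the integers $c_\omega,c'_\omega$ do not depend on $n,u,v,R$. Condition on the residue $u_0$ of $u$ modulo $w!$, and write $u=u_0+w!\,k$. As $R\to\infty$, the law of $(k,v)$ gives a translation-invariant mean on $\Z^2$. By (C), we may instead average over $k$ first and over $v$ afterwards. The inner average has the form \eqref{I-def} with $E=w!\,B/Q$, which proves \eqref{Lambda-I}.

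Write $f_a=f_a^\perp+f_a^*+f_a^{\rm err}$. Here $f_a^\perp$ is the component orthogonal to all eigenfunctions, $f_a^*$ is a finite partial sum of the eigenfunction expansion, and $\|f_a^{\rm err}\|_2\le\kappa$. The last piece contributes at most $\kappa$ to the seminorm. For the first piece, the terms $a=a'$ contribute at most $\sum_a\pi(a)^2\le\kappa$. The terms $a\ne a'$ contribute $o(1)$, by \eqref{Lambda-I} and Lemma~\ref{lem:recip}(i). It remains to treat $f_a^*$.

\emph{Step 2: resonant frequencies.}
Consider the finitely many pairs $(a,\theta)$, with $\theta\in[0,1)$, for which the eigenvalue $e(\theta)$ occurs in $f_a^*$. Each $\theta$ is irrational. Group the pairs by the class of $\theta/a^2$ in $\R/\Q$, and choose a representative $\eps\in\R\setminus\Q$ for each class that occurs. This gives an orthogonal decomposition $f_a^*=\sum_\eps f_{a,\eps}$ and an integer $q_1$ such that
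\begin{equation}\label{eigen}
T^mf_{a,\eps}=e(a^2\eps m)f_{a,\eps}\qquad\text{whenever }q_1\mid m .
\end{equation}
The terms $a=a'$ again contribute at most $\kappa$. The terms with $a\ne a'$ and $\eps\ne\eps'$ contribute $o(1)$, by \eqref{Lambda-I} and Lemma~\ref{lem:recip}(ii). Since $\sum_\eps\|f_{a,\eps}\|_2^2\le1$, it suffices to prove for each $\eps$ that
\begin{equation}\label{resonant}
\sum_{a\ne a'}\pi(a)\pi(a')|\Lambda_{a,a'}(f_{a,\eps},f_{a',\eps})|\le3\kappa\sum_a\pi(a)\|f_{a,\eps}\|_2^2
\end{equation}
when $N$ is large and $B$ is sufficiently divisible.

Take $B$ divisible by $q_1a_*^2\sigma$ for every possible $\sigma$. The point $\ell_{a,\sigma}(n,u,v)$ is obtained by adding $Bu/(a^2\sigma)$ to the first coordinate of $\tau_{a,\sigma}^{-1}(n,u,v)$. Regarding $f_{a,\eps}$ as a function on $\Omega$, we deduce from \eqref{eigen} that
\[ (f_{a,\eps}\circ\ell_{a,\sigma})(F\circ\tau_{a,\sigma}^{-1})=e(\eps Bu/\sigma)\cdot(f_{a,\eps}F)\circ\tau_{a,\sigma}^{-1}.\]
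The phase does not depend on $a$, so it cancels in $\Lambda_{a,a'}$.

There are finitely many $T^{q_1}$-ergodic components of $X$, and $U_1,V$ preserve the corresponding partition of $\Omega$. It is enough to prove \eqref{resonant} on each component, with normalised measure. There we may write $f_{a,\eps}=c_a\chi_a$, where $c_a\ge0$ is constant and $|\chi_a|=1$. We omit any $a$ with $c_a=0$.

Let $\mathfrak A=\{\xi:\|q_0Q\xi\|\le C_0/N\}$, with $q_0,C_0$ as in Lemma~\ref{lem:weyl}. Let $\mathcal P$ be the spectral projection of $U_1$ onto $\mathfrak A$, and put $p_a=\|\mathcal P(\chi_aF)\|$. By Lemma~\ref{lem:weyl} and the spectral theorem,
\[ |\Lambda_{a,a'}(f_{a,\eps},f_{a',\eps})|\le c_ac_{a'}(p_ap_{a'}+\kappa)\qquad(a\ne a').\]
Now $(\sum_a\pi(a)c_ap_a)^2\le\kappa\sum_a\pi(a)c_a^2\cdot\sum_ap_a^2$. So \eqref{resonant} will follow from
\begin{equation}\label{bessel}
\sum_ap_a^2\le1+o(1).
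\end{equation}

\emph{Step 3: proof of \eqref{bessel}.}
Let $\mathcal M$ be multiplication by $e(\eps BDv/a_*)$. This unitary operator commutes with $U_1$. By \eqref{eigen}, $\overline{\chi_a}\,U_1\chi_a=\mathcal M^{a^2}U_1$ as operators. Hence $\mathcal P_a=\overline{\chi_a}\,\mathcal P\chi_a$ is the spectral projection of $\mathcal M^{a^2}U_1$ onto $\mathfrak A$, and $p_a=\|\mathcal P_aF\|$. The projections $\mathcal P_a$ commute, so
\[ \sum_a\|\mathcal P_aF\|^2\le\|F\|^2+\sum_{a\ne a'}\|\mathcal P_a\mathcal P_{a'}F\|^2 .\]
The product $\mathcal P_a\mathcal P_{a'}$ is dominated by the spectral projection of $\mathcal M^{a^2-a'^2}$ onto $\mathfrak A-\mathfrak A$. Since $\eps$ is irrational, $(a^2-a'^2)\eps BDv/a_*$ equidistributes modulo $1$ as $R\to\infty$. As $|F|\le1$, the spectral measure of $\mathcal M^{a^2-a'^2}$ at $F$ is dominated by Lebesgue measure. Hence $\|\mathcal P_a\mathcal P_{a'}F\|^2\le4C_0/N$, and \eqref{bessel} follows.
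\end{proof}

\section{Refactorising a product}

We return to the system of Section~\ref{sec:var}. For a colour $c$ and $a\in\N$, put $f_{a,c}(n)=1_{A_c}(an)$. Call $q$ a \emph{modulus} for a level $\pi$ if
\[ \|\E(f_{a,c}\mid\I_\infty)-\E(f_{a,c}\mid\I_q)\|_2\le\kappa \]
for all colours $c$ and all $a$ in the support of $\pi$. Moduli exist by martingale convergence. We fix one for each level and define
\[ d_{\pi,c}=\E_{a\sim\pi}\E(f_{a,c}\mid\I_q).\]
We use versions of the conditional expectations which are nonnegative, exactly $T^q$-invariant, and sum to $1$ over $c$.

Let $\Sigma$ be as in \eqref{Sigma}, and suppose that $a^2\sigma\mid B$ for all $a,\sigma$ in the supports of $\pi,\Sigma$. The \emph{failure set} $Z=Z(\pi,\Sigma,B,D,c)$ consists of the points $(n,u,v)\in\Omega$ with $u\ge1$ for which no such pair $(a,\sigma)$ puts both $x+y+z$ and $xy+yz+zx$ in $A_c$. Here $x,y,z$ are given by \eqref{xyz}. Both expressions are affine in $n$, so this makes sense for $n\in X$.

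\begin{proposition}\label{prop:main}
Let $\pi$ be a level. Choose $M$ sufficiently divisible, then $N\ge1/\kappa$ sufficiently large, then $B$ sufficiently divisible, and then $w$ sufficiently large. Let $\pi'$ be the law of $B/\sigma$ for $\sigma\sim\Sigma$. Then $\pi'$ is a level, and for every $w$-admissible $D$ and every colour $c$,
\[ \limsup_{R\to\infty}\EE_R\,d_{\pi,c}(n)\,d_{\pi',c}(nu)\,1_Z(n,u,v)\ll\kappa^{1/4}.\]
\end{proposition}

\begin{proof}
The atoms of $\pi'$ have mass at most $1/N$, so it is a level. We drop $c$ from the notation. Let $q,q'$ be the moduli of $\pi,\pi'$. Put $g_a=\E(f_a\mid\I_q)$ and $g'_\sigma=\E(f_{B/\sigma}\mid\I_{q'})$, and
\[ G_\sigma(n,u,v)=f_{B/\sigma}(nu-\sigma^3BD^2v^2).\]
Functions involving $nu$ are taken to vanish for $u\le0$.

If $(n',u',v)=\tau_{a,\sigma}(n,u,v)$, then $x+z=an'$ and $y+z=Bu'/(a\sigma)$. Hence
\[ x+y+z=a\,\ell_{a,\sigma}(n',u',v),\qquad xy+yz+zx=\frac B\sigma\big(n'u'-\sigma^3BD^2v^2\big).\]
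Work in the Hilbert space of Section~\ref{sec:uv}, and let $F=1_Z$. By the definition of $Z$, and the invariance of $\EE$ under $\tau_{a,\sigma}$,
\begin{equation}\label{zero}
\E_{j\in[J]}\E_{\sigma\sim\Sigma_j}\big\langle G_\sigma,\ \E_{a\sim\pi}(f_a\circ\ell_{a,\sigma})(F\circ\tau_{a,\sigma}^{-1})\big\rangle=0 .
\end{equation}
We make three replacements in \eqref{zero}, each at a cost of $O(\kappa^{1/2})$.

First we replace $f_a$ by $g_a$. The contribution of $f_a-\E(f_a\mid\I_\infty)$ is bounded by Proposition~\ref{prop:sum}, applied for each $j$ with $Q=M^j$ and with $N_j$ in place of $N$. The contribution of $\E(f_a\mid\I_\infty)-g_a$ is at most $\kappa$. We may assume that $qa^2\sigma\mid B$ throughout, and then $g_a\circ\ell_{a,\sigma}=g_a(n)$.

Next, define operators $\mathcal T_jH=\E_{a\sim\pi,\sigma\sim\Sigma_j}H\circ\tau_{a,\sigma}$ and $\Pi_j=\mathcal T_j^*\mathcal T_j$. The operators of multiplication by $g_a(n)$ are self-adjoint contractions which commute with one another and with $U_1,V$. So Lemma~\ref{lem:scales} and the joint spectral theorem give
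\[ \E_j\E_{\sigma\sim\Sigma_j}\big\|\E_{a\sim\pi}g_a(n)\big(F\circ\tau_{a,\sigma}^{-1}-\Pi_jF\big)\big\|^2\ll\kappa .\]
We may therefore replace $F\circ\tau_{a,\sigma}^{-1}$ by $\Pi_jF$. The left side of \eqref{zero} has now become
\[ \E_j\big\langle\E_{\sigma\sim\Sigma_j}G_\sigma,\ d_\pi(n)\,\Pi_jF\big\rangle .\]

Finally we replace $\E_{\sigma\sim\Sigma_j}G_\sigma$ by $\gamma_j:=\E_{\sigma\sim\Sigma_j}g'_\sigma(nu)$. For large $w$ we have $q'\mid D$, so the difference is
\[ \E_{\sigma\sim\Sigma_j}(f_{B/\sigma}-g'_\sigma)(nu-\sigma^3BD^2v^2).\]
Expand its squared norm. The diagonal terms contribute at most $1/N$. For large $w$ the numbers $\sigma^3BD^2$ are $w$-smooth. Proposition~\ref{prop:square} then bounds each other term by $\kappa+O(w^{-1/8})\ll\kappa$.

We have shown that $\E_j\langle d_\pi(n)\gamma_j,\Pi_jF\rangle\ll\kappa^{1/2}$. Put $\phi_j=d_\pi(n)\gamma_jF$, so that $0\le\phi_j\le F$ and $\phi_j\le d_\pi(n)\gamma_j$. The operators $\mathcal T_j$ and $\Pi_j$ are averages of compositions with maps preserving $\EE$. Therefore
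\begin{equation}\label{positivity}
\langle d_\pi(n)\gamma_j,\Pi_jF\rangle\ge\langle\phi_j,\Pi_j\phi_j\rangle=\|\mathcal T_j\phi_j\|^2\ge(\EE\phi_j)^2 .
\end{equation}
It follows that $\E_j\EE\phi_j\ll\kappa^{1/4}$. Since $\E_j\gamma_j=d_{\pi'}(nu)$, this is the required bound.
\end{proof}

\section{Proof of the main theorem}

\subsection{Setting up parameters}
Put $m=2r+1$, $\rho_0=1$ and $\rho_k=\rho_{k-1}^2/(4r)$. Choose $\kappa$ so that $r^5\kappa^{1/4}\rho_m^{-5}$ is smaller than a suitable absolute constant.

For $k=1,\dots,m$ we construct a measure $\Sigma^{(k)}$ of the form \eqref{Sigma}, with parameters $M^{(k)},N^{(k)}$, together with an integer $B_k$, a colour $c_k$ and a set $P_k\subseteq X$. We write $\pi_k$ for the law of $B_k/\sigma$ with $\sigma\sim\Sigma^{(k)}$, and set $P_0=X$. We require the following.
\begin{enumerate}
\item[(a)] $\pi_k$ is a level. For each $i<k$, the parameters $M^{(k)},N^{(k)},B_k$ are valid choices of $M,N,B$ in Proposition~\ref{prop:main} for $\pi=\pi_i$.
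\item[(b)] $P_k\subseteq P_{k-1}$, the set $P_k$ lies in some $\I_q$, and $\mu(P_k)\ge\rho_k$.
\item[(c)] $d_{\pi_k,c_k}\ge1/r$ on $P_k$.
\item[(d)] If $c_i=c_j=c_k$ for some $i<j<k$, then the conclusion of Theorem~\ref{thm:main} holds.
\end{enumerate}
Some colour occurs three times among $c_1,\dots,c_m$, so this will prove the theorem.

\subsection{The inductive step}
Suppose that the construction has been carried out up to $k-1$, and write $P=P_{k-1}$. Choose $M^{(k)}$ and then $N^{(k)}\ge1/\kappa$ as required by (a). There is then an integer $B^*$ such that (a) holds whenever $B^*\mid B_k$.

Let $w\ge B^*$ be large. For $j<k$ and $\sigma$ in the support of $\Sigma^{(k)}$, the number
\[ D_{j,\sigma}=\frac{(w!)^2}{\sigma B_j^2} \]
is $w$-admissible. For $i<j<k$ with $c_i=c_j$, put $Z_{i,j,\sigma}=Z(\pi_i,\Sigma^{(j)},B_j,D_{j,\sigma},c_j)$. Define
\[ \Psi(u,v)=\sum_{\substack{i<j<k\\ c_i=c_j}}\E_{\sigma\sim\Sigma^{(k)}}\ \mu\{n\in P\cap P/u:(n,u,v)\in Z_{i,j,\sigma}\}.\]
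If $n\in P\cap P/u$, then $d_{\pi_i,c_i}(n)\,d_{\pi_j,c_j}(nu)\ge r^{-2}$ by (b) and (c). So Proposition~\ref{prop:main} gives $\EE_R\Psi\ll r^4\kappa^{1/4}$ for all large $w$ and all $R\ge R_0(w)$.

Choose such $w$ and $R$ by Lemma~\ref{lem:rec}. We obtain positive integers $u,v$, with $u$ odd, such that $\mu(P\cap P/u)\ge\rho_{k-1}^2/4$ and $\Psi(u,v)\ll r^4\kappa^{1/4}\rho_{k-1}^{-4}$. By the choice of $\kappa$,
\begin{equation}\label{Psi-small}
\Psi(u,v)<\rho_k/r .
\end{equation}
Set $B_k=(w!)^2uv$, so that (a) holds. Since $\sum_cd_{\pi_k,c}=1$, there is a colour $c_k$ for which
\[ P_k:=\{n\in P\cap P/u:d_{\pi_k,c_k}(n)\ge1/r\} \]
has measure at least $\rho_{k-1}^2/(4r)=\rho_k$. This gives (b) and (c).

To verify (d), suppose that $c_i=c_j=c_k=c$ with $i<j<k$. We take the modulus $q$ of $\pi_k$ to be divisible enough that $P\in\I_q$; this is permitted, as any multiple of a modulus is a modulus and Proposition~\ref{prop:main} holds for every choice. Then $P_k\in\I_q$, and so
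\[ \E_{\sigma\sim\Sigma^{(k)}}\ \mu\{n\in P_k:(B_k/\sigma)n\in A_c\}=\int_{P_k}d_{\pi_k,c}\,d\mu\ge\rho_k/r .\]
Compare this with \eqref{Psi-small}. For some $\sigma$, a set of $n$ of positive measure satisfies both $(B_k/\sigma)n\in A_c$ and $(n,u,v)\notin Z_{i,j,\sigma}$. Hence there are $a$ in the support of $\pi_i$ and $\sigma'$ in the support of $\Sigma^{(j)}$ such that, with
\[ x=an,\qquad y=\frac{B_j}{a\sigma'}u,\qquad z=\sigma'B_jD_{j,\sigma}v,\]
the three quantities
\[ x+y+z,\qquad xy+yz+zx,\qquad xyz=B_j^2D_{j,\sigma}nuv=(B_k/\sigma)n \]
all lie in $A_c$ for a set of $n$ of positive measure. The set of all such $n$ is clopen, so it contains infinitely many positive integers.

Finally, $u$ is odd and $D_{j,\sigma}$ is even, so $z$ is divisible by a higher power of $2$ than $y$. Thus $y\ne z$, and $x>\max(y,z)$ for large $n$. This proves (d), and with it Theorem~\ref{thm:main}. \qed

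\section{Further remarks}

With four variables, fixing the product leaves a sum and two middle expressions. Our first application of Cauchy--Schwarz removes only one expression, and for the cubic one the translation that would replace $\tau_{a,\sigma}$ is not integral. We do not know whether Theorem~\ref{thm:main} extends to four variables.

One may also ask for $x,y,z$ themselves to have the same colour as their symmetric functions. Local periodicity would then no longer be the only obstruction to equidistribution. The identity $(x+y+z)^2=x^2+y^2+z^2+2(xy+yz+zx)$ shows that quadratic phases would have to be taken into account.

\end{document}
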